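# Extreme amenability, difference sets and characters

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pestov proved that a topological group is extremely amenable exactly when $SS^{-1}$ is dense for every big set $S$. We show that in an abelian group the set $S-S$ absorbs convex hulls, up to an error controlled by the number of translates of $S$ needed to cover the group. As a result, for all real topological vector spaces and all abelian groups of bounded exponent, Pestov's condition can be replaced by the a priori much weaker absence of continuous characters. A different argument gives the same for all factor-groups of $L^r$, $2\le r<\infty$. This settles the Glasner–Pestov problem for these classes. We also construct an extremely amenable $k_\omega$-topology on the integers, and note a counterexample to Pestov's conjecture on Ellis' problem.

## 0. Introduction

A topological group $G$ is *extremely amenable* if each of its continuous actions on a nonempty compact space has a fixed point. A set $S\subseteq G$ is *big* if $FS=G$ for some finite $F$. Answering a question of Granirer, Pestov [P1, Theorems 7.1 and 8.1] showed that an element of $G$ acts trivially on the universal minimal flow $\mathcal M(G)$ if and only if it lies in $\overline{SS^{-1}}$ for every big $S$. In particular, extreme amenability means that all the sets $SS^{-1}$ are dense.

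Does one have to examine all big sets? In an abelian group the most obvious ones are the preimages of arcs under continuous characters. If these suffice, then every *minimally almost periodic* abelian group, that is, one without nontrivial continuous characters, is extremely amenable. Whether this is so was asked by Glasner [G] for monothetic groups and by Pestov [P2, Question 3] for abelian groups in general.

The implication is known for Polish groups with metrizable universal minimal flow (Nguyen Van Thé [N]) and for groups without nontrivial unitary representations (Herer and Christensen [HC]; see [B, SS] for further examples). The work closest to ours is that of Farah and Solecki [FS] and Sabok [S], who brought the Borsuk–Ulam theorem into the subject. Sabok proved that $L_0(\phi,A)$ is extremely amenable for every diffuse submeasure $\phi$ and every abelian $A$. He thereby solved the problem for vector spaces of the form $L_0(\phi,\mathbb R)$.

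Our main tool, obtained in Sections 2 and 3, is an inclusion valid in every abelian group. If $k$ translates of $S$ cover $G$, then for every $V\subseteq G$,
$$\operatorname{co}V\subseteq S-S+\underbrace{V+\dots+V}_{3k-2}.$$
Here $\operatorname{co}V$ is a group-theoretic version of the convex hull. The number $3k-2$ depends neither on $G$ nor on the length of the convex combinations involved. Section 4 treats, by harmonic analysis, some Banach–Lie groups about which this inclusion says nothing.

In Section 5 we obtain the sharpened criterion. *For real topological vector spaces, for abelian groups of bounded exponent, and for factor-groups of $L^r$ with $2\le r<\infty$, an element acts trivially on $\mathcal M(G)$ as soon as every continuous character is trivial on it.* In particular, a real topological vector space is extremely amenable if and only if its dual is zero. No metrizability or completeness is assumed. We do not solve the problem for all abelian groups, and the monothetic case remains open.

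Section 6 answers in the negative Questions 4 and 5 of [P2], on free actions of $k_\omega$-groups. Section 7, which is independent of the rest, refutes Conjecture 11.5 of [P1].

## 1. Two Kernels

Topological groups are Hausdorff and flows are compact. Abelian groups are written additively, and $\Sigma_mA$ stands for the sum of $m$ copies of a set $A$. Denote by $N(G)$ the kernel of the action of $G$ on $\mathcal M(G)$. It is a closed normal subgroup, and it acts trivially on every minimal flow.

**THEOREM 1.1** (Pestov [P1, Theorem 7.1]). *$N(G)$ is the intersection of the sets $\overline{SS^{-1}}$ over all big $S\subseteq G$.* $\square$

For abelian $G$, let $B(G)$ be the intersection of the kernels of all continuous characters. Each such character $\chi$ yields a minimal flow $\overline{\chi(G)}$, so $N(G)\subseteq B(G)$. Our concern is the reverse inclusion.

**PROPOSITION 1.2.** *The class of abelian topological groups with $N(G)=B(G)$ is closed under direct products. It contains every abelian group having an open subgroup in the class.*

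**PROOF.** We first check that a continuous homomorphism $\varphi\colon H\to G$ of abelian groups takes $N(H)$ into $N(G)$. If $h\in N(H)$, then $\varphi(h)$ fixes every point of a minimal $H$-subflow of $\mathcal M(G)$. The fixed set of $\varphi(h)$ is closed and $G$-invariant, so it is all of $\mathcal M(G)$.

Let $G=\prod G_\alpha$ with factors in the class, and let $g\in B(G)$. Then $g_\alpha\in B(G_\alpha)=N(G_\alpha)$ for all $\alpha$. Hence all finitely supported truncations of $g$ lie in the closed subgroup $N(G)$, and so does $g$.

Let $H$ be an open subgroup of $G$ belonging to the class. Characters separate the points of the discrete group $G/H$, and continuous characters of $H$ extend continuously to $G$. Thus $B(G)\subseteq B(H)=N(H)\subseteq N(G)$. $\square$

## 2. Colourings of Cubes and Closed Pseudo-Orbits

Given a colouring of a cube in $\mathbb Z^n$, we look for two points of the same colour whose difference agrees with $(1,\dots,1)$ in almost all coordinates. Modulo 2 this follows from Lovász's theorem on Kneser graphs [L], as exploited by Kříž [K]. Sabok [S] linked graphs of this kind on $\mathbb Z^n$ to extreme amenability. Recently Liu, Wu, Yang and Zhang [LWYZ] proved that the Cayley graph of $(\mathbb Z/p)^n$ generated by the Hamming ball of radius $p\sqrt n$ about $(1,\dots,1)$ has chromatic number at least $\sqrt n/p^3$.

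We have to take $p$ comparable with $n$, and so we need an estimate that does not deteriorate as they grow.

**THEOREM 2.1.** *Let $p$ be a prime and $P=\{0,1,\dots,p-1\}\subseteq\mathbb Z$. For every colouring $c\colon P^n\to\{1,\dots,k\}$ there are $x,y\in P^n$ with $c(x)=c(y)$ and*
$$\bigl|\{i: y_i\ne x_i+1\}\bigr|\le\frac{n+3(k-1)(p-1)}{p}.$$

Let $E_m$ be the join of $m+1$ copies of $\mathbb Z/p$, with the diagonal action. It is $(m-1)$-connected, and we use the following standard case of Dold's theorem [D]:

*Every continuous equivariant map from $E_m$ to an $m$-dimensional real orthogonal representation of $\mathbb Z/p$ without nonzero fixed vectors has a zero.*

We let $\mathbb Z/p$ act on closed paths in the cube by rotating time. Dold's theorem requires about $kp$ parameters, and each parameter introduces a few errors. These errors are shared among $p$ moments of time, and we need only one good moment. The parametrization by cuts is borrowed from necklace splitting [A]. The $\mathbb Z/p$-index of spaces of periodic sequences was used, for a different purpose, by Tsukamoto, Tsutaya and Yoshinaga [TTY].

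**PROOF.** Let $\Omega$ be the set of right-continuous step functions
$$\omega=(\omega_1,\dots,\omega_n)\colon\mathbb R/p\mathbb Z\to P^n.$$
Metrize it by letting $d(\omega,\omega')$ be the Lebesgue measure of $\{\omega\neq\omega'\}$. The group $\mathbb Z/p$ acts isometrically by $(R_a\omega)(\tau)=\omega(\tau-a)$.

For $t\in\mathbb Z/p$ put $I_t=[t,t+1)$. Call a pair $(i,t)$ *regular* for $\omega$ if there is an integer $b$ with $\omega_i\equiv b$ on $I_t$ and $\omega_i\equiv b+1$ on $I_{t+1}$. Otherwise call it a *defect*. The number $D(\omega)$ of defects is invariant under rotations. Every coordinate has at least one defect, since an integer cannot increase at each step round a circle. The path $\kappa$ given by
$$\kappa_i(\tau)=\lfloor\tau\rfloor,\qquad 0\le\tau<p,$$
has exactly one defect in each coordinate, at $t=p-1$. Thus $D(\kappa)=n$.

*Step 1: a contraction which creates few defects.* For $s\in[0,1]$ and $0\le\tau<p$ set
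$$H(\omega,s)_i(\tau)=\begin{cases}\kappa_i(\tau)&\text{if }(i-1)p+\tau<snp,\\ \omega_i(\tau)&\text{otherwise.}\end{cases}$$
Then $H(\omega,0)=\omega$ and $H(\omega,1)=\kappa$. The map $H$ is continuous, because
$$d\bigl(H(\omega,s),H(\omega',s')\bigr)\le d(\omega,\omega')+np|s-s'|.$$
We claim that
$$D(H(\omega,s))\le D(\omega)+3.\tag{1}$$
A completely overwritten coordinate has one defect, which is no more than it had before. An untouched coordinate keeps its defects. At most one coordinate $i$ remains, and it is overwritten on an interval $[0,u)$ with $0<u<p$. Put $j=\lfloor u\rfloor$. If $0\le t\le j-2$, the pair $(i,t)$ is now regular. If $j+1\le t\le p-2$, nothing has changed on $I_t\cup I_{t+1}$. So new defects can occur only at $t=j-1,\ j,\ p-1$, which proves (1).

*Step 2: maps from the joins.* We construct continuous equivariant maps $\Phi_m\colon E_m\to\Omega$ such that
$$D(\Phi_m(z))\le n+3m\quad\text{for all }z\in E_m.\tag{2}$$
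Put $\Phi_0(a)=R_a\kappa$. Represent the points of $E_{m+1}=E_m*\mathbb Z/p$ by triples $(z,s,a)\in E_m\times[0,1]\times\mathbb Z/p$, where $a$ is forgotten when $s=0$ and $z$ is forgotten when $s=1$. Define
$$\Phi_{m+1}(z,s,a)=R_aH\bigl(R_{-a}\Phi_m(z),s\bigr).$$
This equals $\Phi_m(z)$ at $s=0$ and $R_a\kappa$ at $s=1$, so it is well defined and continuous on the join. It is equivariant because $\Phi_m$ is. The bound (2) follows from (1) by induction.

*Step 3: balancing the colours.* Let $\theta_{t,j}(\omega)$ be the measure of $\{\tau\in I_t:c(\omega(\tau))=j\}$. This is a continuous function of $\omega$. Put $m=(k-1)(p-1)$ and consider
$$E_m\ni z\mapsto\bigl(\theta_{t,j}(\Phi_m(z))-\theta_{t+1,j}(\Phi_m(z))\bigr)_{t\in\mathbb Z/p,\ 1\le j\le k-1}.$$
This is an equivariant map into the space of arrays $(w_{t,j})$ with $\sum_tw_{t,j}=0$ for each $j$, on which $\mathbb Z/p$ acts by shifting $t$. That space has dimension $m$ and no nonzero fixed vector. Hence the map vanishes at some $z$.

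Put $\omega=\Phi_m(z)$. Then $\theta_{t,j}(\omega)$ is independent of $t$ for $j<k$. The same holds for $j=k$, since $\sum_j\theta_{t,j}=1$. In particular, some colour is taken by $c\circ\omega$ on every interval $I_t$.

By (2), some $t$ occurs in at most $(n+3m)/p$ defects of $\omega$. Choose $\tau\in I_t$ and $\tau'\in I_{t+1}$ so that $x=\omega(\tau)$ and $y=\omega(\tau')$ have the same colour. Then $y_i=x_i+1$ whenever $(i,t)$ is regular. $\square$

## 3. Difference Sets and Convex Hulls

For a subset $V\ni0$ of an abelian group put
$$V_{(n)}=\{v: jv\in V\text{ for all integers }|j|\le n\},\qquad \operatorname{co}V=\bigcup_{n\ge1}\Sigma_nV_{(n)}.$$
One may think of $V_{(n)}$ as $\frac1nV$, so that $\operatorname{co}V$ consists of averages of elements of $V$. It contains the subgroup generated by all the subgroups lying in $V$.

**THEOREM 3.1.** *Let an abelian group $G$ be covered by $k$ translates of a set $S$, and let $0\in V\subseteq G$. Then*
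$$\operatorname{co}V\subseteq S-S+\Sigma_{3k-2}V.$$

**PROOF.** Let $g=v_1+\dots+v_n$ with $v_i\in V_{(n)}$. If $n=1$, then $g\in V$ and we are done. Otherwise Bertrand's postulate gives a prime $p$ with $n/2<p\le n$.

For $x\in P^n$ put $\varphi(x)=\sum x_iv_i$, and colour $x$ by one of the $k$ translates of $S$ that contains $\varphi(x)$. Theorem 2.1 yields $x,y$ with $\varphi(y)-\varphi(x)\in S-S$ such that the set $J=\{i:y_i\ne x_i+1\}$ has fewer than $2+3(k-1)$ elements. Thus $|J|\le3k-2$. Now
$$g=\varphi(y)-\varphi(x)+\sum_{i\in J}(x_i+1-y_i)v_i.$$
Each term of the last sum lies in $V$, because $|x_i+1-y_i|\le p\le n$. $\square$

For an abelian topological group, let $C(G)$ be the closed subgroup generated by $\bigcap_V\overline{\operatorname{co}V}$, where $V$ runs over the neighbourhoods of zero.

**COROLLARY 3.2.** *For every abelian topological group, $C(G)\subseteq N(G)$. Consequently $G$ is extremely amenable if and only if $S-S$ is dense for those big sets $S$ which are unions of cosets of $C(G)$.*

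**PROOF.** If $k$ translates of $S$ cover $G$, Theorem 3.1 gives
$$\bigcap_V\overline{\operatorname{co}V}\subseteq\bigcap_V\bigl(S-S+\Sigma_{3k-1}V\bigr)=\overline{S-S}.$$
So $C(G)\subseteq N(G)$ by Theorem 1.1. Hence $G$ and $G/C(G)$ have the same minimal flows, and the second claim follows from Theorem 1.1 applied to $G/C(G)$. $\square$

**COROLLARY 3.3.** *Let $G$ be an abelian topological group such that, for each neighbourhood $V$ of zero, the subgroups contained in $V$ generate a dense subgroup. Then $G$ is extremely amenable.* $\square$

This contains Sabok's theorem. Indeed, if $\phi$ is diffuse, a simple function in $L_0(\phi,A)$ is a sum of functions supported on sets of small submeasure, and each of these generates a small subgroup.

In two large classes of groups, Corollary 3.2 determines $N(G)$ completely.

**THEOREM 3.4.** *For every real topological vector space $E$, both $N(E)$ and $B(E)$ equal the intersection of the kernels of all continuous linear functionals.*

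**PROOF.** Call this intersection $L$. Considering the characters $e^{it\ell}$, where $t\in\mathbb R$ and $\ell\in E^*$, we see that $B(E)\subseteq L$. It therefore suffices to prove $L\subseteq C(E)$.

Let $g\in L$ and let $V$ be an open balanced neighbourhood of zero. The ordinary convex hull of $V$ is open, so by the Hahn–Banach theorem it contains $2g$. Write
$$2g=\sum_{i=1}^d\lambda_iw_i,\qquad w_i\in V,\quad\lambda_i>0,\quad\sum\lambda_i=1.$$
Put $n=2d$, $n_i=\lceil d\lambda_i\rceil$ and $u_i=\lambda_iw_i/(2n_i)$. Since $n\lambda_i/(2n_i)\le1$ and $V$ is balanced, $u_i\in V_{(n)}$. Moreover $g=\sum n_iu_i$ and $\sum n_i\le n$. Adding zero summands if necessary, we get $g\in\Sigma_nV_{(n)}$. $\square$

For example, if $0<r<1$, the quotient of $\ell^r$ by any closed weakly dense subspace is extremely amenable. Ribe [R] constructed a quasi-Banach space in which $L$ is a line. Thus $N(G)$ can be isomorphic to $\mathbb R$, and need not itself be extremely amenable.

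**THEOREM 3.5.** *Let an abelian topological group $G$ have a base of neighbourhoods of zero which are unions of subgroups. Then both $N(G)$ and $B(G)$ equal the intersection of all open subgroups.*

**PROOF.** Every open subgroup contains $B(G)$. If a neighbourhood $V$ is a union of subgroups, then $V_{(n)}=V$ for all $n$, and $\operatorname{co}V$ is the open subgroup generated by $V$. So the intersection of all open subgroups lies in $C(G)\subseteq N(G)\subseteq B(G)$. $\square$

The hypothesis holds whenever $G$ has finite exponent $m$: for any neighbourhood $U$ of zero, $U_{(m)}$ is a smaller neighbourhood which is a union of subgroups. It also holds for topological vector spaces over non-archimedean local fields, where balanced neighbourhoods are stable under multiplication by integers. For exponent 2, Lovász's theorem would suffice in place of Theorem 2.1.

## 4. Factor-Groups of $L^r$

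If $\Gamma$ is a discrete subgroup of a Banach space $E$, then $C(E/\Gamma)=0$. Yet $E/\Gamma$ may be minimally almost periodic, even for a Hilbert space $E$ [B]. Such groups call for another method.

Like Herer and Christensen [HC], we use the unitary representation arising from an invariant measure. Here $G$ may have many unitary representations, and the task is to extract a continuous character from this particular one. We need two classical facts.

(LP) Every finite subset of a nonzero real space $L^r(\mu)$ lies in a subspace having a basis $e_1,\dots,e_d$ with $\|t\|_r\le\|\sum t_je_j\|\le2\|t\|_r$ for all $t\in\mathbb R^d$ (Lindenstrauss and Pełczyński [LP]).

(W) For a measure-preserving flow $(T_s)_{s\in\mathbb R}$ on a probability space and $1<q<\infty$, the maximal function $h^*=\sup_{s>0}\frac1s\int_0^s|h\circ T_u|\,du$ satisfies $\|h^*\|_q\le A_q\|h\|_q$, where $A_q$ depends only on $q$ (Wiener [W]).

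**THEOREM 4.1.** *Let $E=L^r(\mu)$ with $2\le r<\infty$, let $\Gamma$ be any closed additive subgroup of $E$, and let $G=E/\Gamma$. Then $N(G)=B(G)$.*

**PROOF.** Realize $X=\mathcal M(G)$ as a subflow of the greatest ambit $\mathcal S(G)$, and write $T_v$ for the action of $v\in E$. Since $G$ is abelian, $X$ carries an invariant Radon probability measure $\nu$. By minimality, $\nu$ has full support. Suppose that $T_gx\ne x$ for some $g\in E$ and $x\in X$. We must find $\ell\in E^*$ such that $e^{i\ell}$ is trivial on $\Gamma$ but not at $g$.

*Step 1: a Lipschitz function.* Choose a uniformly continuous $f_0\colon G\to[0,1]$ whose extension to $\mathcal S(G)$ separates $x$ from $T_gx$. The functions
$$a\mapsto\inf_{v\in E}\bigl(f_0(T_va)+L\|v\|\bigr)$$
take values in $[0,1]$, are $L$-Lipschitz for the quotient metric, and converge uniformly to $f_0$ as $L\to\infty$. Fix a large $L$, extend the corresponding function to $\mathcal S(G)$, and restrict it to $X$. We obtain a continuous $f_1\colon X\to[0,1]$ with $f_1\circ T_g\ne f_1$ and
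$$\|f_1\circ T_v-f_1\|_\infty\le L\|v\|\qquad(v\in E).\tag{3}$$
Define $\eta>0$ by $3\eta=\|f_1\circ T_g-f_1\|_{L^2(\nu)}$.

*Step 2: a spectral measure.* Fix a finite set $\Gamma_0\subseteq\Gamma$. Choose a subspace containing $\Gamma_0\cup\{g\}$ as in (LP), and identify it with $\mathbb R^d$. Let $\rho$ be a smooth probability density on it, supported in $\{t:L\|t\|_E\le\eta\}$, and put
$$f=\int\rho(t)\,f_1\circ T_t\,dt.$$
Then $0\le f\le1$, the function $f$ satisfies (3), and $\|f\circ T_g-f\|_2\ge\eta$. Moreover, $f$ is smooth along the orbits of $\mathbb R^d$, and its derivatives $D_jf$ in the directions $e_j$ are continuous on $X$. Let $q\in(1,2]$ be the exponent conjugate to $r$. By (3) and (LP), $|\sum t_jD_jf|\le2L\|t\|_r$ for all $t$. Hence
$$\sum_j|D_jf|^q\le(2L)^q\quad\text{everywhere on }X.\tag{4}$$

Bochner's theorem, applied to $t\mapsto\langle f\circ T_t,f\rangle$, gives a positive measure $\sigma$ on $\mathbb R^d$ of mass at most 1 such that
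$$\|f\circ T_t-f\|_2^2=\int|e^{i\xi\cdot t}-1|^2\,d\sigma(\xi).\tag{5}$$
In particular $e^{i\xi\cdot\gamma}=1$ for all $\xi\in\operatorname{supp}\sigma$ and $\gamma\in\Gamma_0$.

*Step 3: a moment estimate.* We claim that
$$\int|\xi_j|^q\,d\sigma\le K_q\int|D_jf|^q\,d\nu,\tag{6}$$
where $K_q$ depends only on $q$. For $q=2$, put $t=se_j$ in (5), divide by $s^2$, and apply Fatou's lemma as $s\to0$.

For $q<2$ there is a constant $c_q>0$ with $|a|^q=c_q\int_0^\infty|e^{isa}-1|^2s^{-1-q}\,ds$ for all real $a$. By (5) and Tonelli's theorem,
$$\int|\xi_j|^q\,d\sigma=c_q\int_X\int_0^\infty|f(T_{se_j}y)-f(y)|^2\,\frac{ds}{s^{1+q}}\,d\nu(y).$$
Let $M$ be the maximal function of $D_jf$ for the flow $(T_{se_j})$. Then $|f(T_{se_j}y)-f(y)|\le\min(1,sM(y))$. So the inner integral is at most $\bigl(\frac1{2-q}+\frac1q\bigr)M(y)^q$, and (6) follows from (W).

*Step 4: the character.* Summing (6) over $j$ and using (4), we get
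$$\int\|\xi\|_q^q\,d\sigma\le K_q(2L)^q.$$
Choose $R$ with $K_q(2L/R)^q\le\eta^2/8$. This choice does not depend on $\Gamma_0$ or $d$. By (5) and Markov's inequality,
$$\int_{\|\xi\|_q\le R}|e^{i\xi\cdot g}-1|^2\,d\sigma\ge\eta^2-4\cdot\frac{\eta^2}8=\frac{\eta^2}2.$$
Hence some $\xi\in\operatorname{supp}\sigma$ has $\|\xi\|_q\le R$ and $|e^{i\xi\cdot g}-1|\ge\eta/2$. By (LP), the functional $t\mapsto\xi\cdot t$ has norm at most $R$. Extending it to $E$ by the Hahn–Banach theorem, we see that the set
$$\{\ell\in E^*:\ \|\ell\|\le R,\ \ |e^{i\ell(g)}-1|\ge\eta/2,\ \ e^{i\ell(\gamma)}=1\text{ for all }\gamma\in\Gamma_0\}$$
is nonempty. These sets are weak$^*$ compact and decrease as $\Gamma_0$ grows. Any point of their intersection is the required functional. $\square$

## 5. The Sharpened Criterion

We now put the pieces together. The equivalence of (i) and (ii) below is Pestov's. What is new is that (iii), or merely (iv), is already sufficient.

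**THEOREM 5.1** (Sharpened Extreme Amenability Criterion). *Let $G$ be an abelian topological group. Suppose that some open subgroup of $G$ is a direct product of groups, each of which is*

- *(a) a real topological vector space, or*
- *(b) a group with a base of neighbourhoods of zero which are unions of subgroups, for example a group of bounded exponent, or*
- *(c) a factor-group of some $L^r(\mu)$, $2\le r<\infty$, by a closed subgroup.*

*Then the following are equivalent for $g\in G$.*

- *(i) $g$ acts trivially on $\mathcal M(G)$.*
- *(ii) $g\in\overline{S-S}$ for every big $S$.*
- *(iii) There is an $m\geq 1$ such that $g\in\overline{\Sigma_m(S-S)}$ for every big $S$.*
- *(iv) $\chi(g)=1$ for every continuous character $\chi$.*

*In particular, $G$ is extremely amenable if and only if it is minimally almost periodic. It acts effectively on $\mathcal M(G)$ if and only if its continuous characters separate points.*

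**PROOF.** (i) $\Rightarrow$ (ii) follows from Theorem 1.1, and (ii) $\Rightarrow$ (iii) is trivial.

(iii) $\Rightarrow$ (iv): Suppose $\delta=|\chi(g)-1|>0$. The set $S=\{x:|\chi(x)-1|<\delta/(4m)\}$ is big, because $\chi(G)$ is totally bounded. On $\overline{\Sigma_m(S-S)}$ we have $|\chi-1|\le\delta/2$, so this set misses $g$.

(iv) $\Rightarrow$ (i): Combine Theorems 3.4, 3.5 and 4.1 with Proposition 1.2. $\square$

Characters cannot detect extreme amenability in arbitrary groups: $\operatorname{Homeo}_+(\mathbb S^1)$ has no nontrivial ones, yet acts transitively on the circle. Commutativity can, however, be relaxed.

**COROLLARY 5.2.** *Let $G$ be a nilpotent topological group such that $A=G/\overline{[G,G]}$ satisfies the hypothesis of Theorem 5.1. This holds, for example, if $G$ has bounded exponent. Then $G$ is extremely amenable if and only if it has no nontrivial continuous characters.*

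**PROOF.** Necessity is clear. If $G$ has no such characters, then $A$ is extremely amenable by Theorem 5.1. Suppose that $Q=G/N(G)$ is nontrivial. Then there is a nontrivial continuous homomorphism from $Q$ to its centre. If $Q$ is abelian, take the identity. Otherwise take $x\mapsto[x,y]$, where $y$ is a noncentral element of the second centre.

Composing with $G\to Q$, we get a homomorphism which factors through $A$. Its image therefore fixes a point of $\mathcal M(G)$. Being central, the image fixes every point. This contradicts the effectiveness of the action of $Q$. $\square$

Neither of our methods covers the following case of the general problem.

**QUESTION 5.3.** Is $\ell^1/\Gamma$ extremely amenable whenever $\Gamma$ is a discrete subgroup and the quotient is minimally almost periodic?

## 6. An Extremely Amenable $k_\omega$-Topology on the Integers

A Hausdorff space is a *$k_\omega$-space* if its topology is determined by a countable cover by compact sets. Veech's theorem says that every locally compact group acts freely on some compact space. Pestov asked whether the same is true of all $k_\omega$-groups, or at least of the abelian ones [P2, Questions 4 and 5]. As he observed, a positive answer would have produced a monothetic minimally almost periodic group which is not extremely amenable.

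**THEOREM 6.1.** *The group $\mathbb Z$ admits an extremely amenable Hausdorff group topology which makes it a $k_\omega$-space.*

**PROOF.** The group of measurable maps from $(0,1)$ to the unit circle, with the $L^1$-metric, is monothetic [G]. Write it additively and identify a dense cyclic subgroup with $\mathbb Z$.

For each $n$, split $(0,1)$ into $n$ equal intervals. Write the generator as $1=a_1+\dots+a_n$, where $a_i$ is trivial outside the $i$-th interval. All multiples of $a_i$ lie within $2/n$ of zero. For $i<n$ choose $v_{n,i}\in\mathbb Z$ within $n^{-3}$ of $a_i$, and put $v_{n,n}=1-\sum_{i<n}v_{n,i}$. Then every $v_{n,i}$ is within $n^{-2}$ of $a_i$. Therefore the finite set
$$K_n=\{jv_{n,i}:|j|\le n,\ 1\le i\le n\}$$
lies within $3/n$ of zero. It follows that $K=\bigcup K_n$, which contains $0$, is compact.

The free abelian topological group $A(K)$ on a compact space is a $k_\omega$-space [Gr]. The canonical homomorphism $A(K)\to\mathbb Z$ is onto. It is continuous for the metric topology, so its kernel is closed. Give $\mathbb Z$ the quotient topology. This is a Hausdorff group topology, and a Hausdorff quotient of a $k_\omega$-space is again a $k_\omega$-space.

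The inclusion of $K$ into $\mathbb Z$ remains continuous. So each neighbourhood $V$ of zero contains $K_n$ for large $n$, and then $1=\sum_iv_{n,i}\in\operatorname{co}V$. By Corollary 3.2, the generator acts trivially on the universal minimal flow. $\square$

## 7. Ellis' Problem and Precompactness

Theorem 1.1 tells us which elements of $G$ are distinguished by minimal flows. Ellis' problem asks whether equivariant maps to minimal flows distinguish all points of the greatest ambit $\mathcal S(G)$. Equivalently, it asks whether the canonical map of $\mathcal S(G)$ onto the enveloping semigroup of $\mathcal M(G)$ is an isomorphism [P1, Corollary 11.3].

Pestov conjectured that this happens only for precompact groups [P1, Conjecture 11.5]. The conjecture has been confirmed for discrete groups [GTWZ] and for several automorphism groups [BZ]. It fails, however, for a locally compact group.

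**PROPOSITION 7.1.** *Let $K=\{\pm1\}^{\mathbb Z}$ with its compact topology, and let $G=K\rtimes\mathbb Z$, where $\mathbb Z$ acts by the shift $(\alpha z)_j=z_{j+1}$. Then $G$ is not precompact, but the points of $\mathcal S(G)$ are separated by continuous equivariant maps to a single minimal flow.*

**PROOF.** The group $G$ has an infinite discrete quotient, so it is not precompact. It acts transitively on $K$ by $(a,m)z=a\cdot\alpha^mz$. For $z\in K$, let $\pi_z\colon\mathcal S(G)\to K$ be the equivariant extension of the orbit map.

Identify $C(\mathcal S(G))$ with the algebra of bounded functions on $G$ which are uniformly continuous for the entourages $\{(x,y):xy^{-1}\in V\}$. Let $\mathcal A$ be the closed subalgebra generated by all $\psi\circ\pi_z$, where $\psi\in C(K)$ and $z\in K$. It suffices to prove $\mathcal A=C(\mathcal S(G))$.

The algebra $\mathcal A$ contains the functions $(a,m)\mapsto a_jz_{j+m}$. Taking $z\equiv1$ gives the coordinates $a_j$. The products $a_0\cdot a_0z_m=z_m$ then give all $\pm1$-valued functions of $m$. Hence $\mathcal A$ contains all bounded functions of $m$.

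Now $(a,m)(b,m)^{-1}=(ab^{-1},0)$. So every $f\in C(\mathcal S(G))$ is a uniform limit of bounded functions depending only on $m$ and on finitely many coordinates of $a$. Each of these is a polynomial in the $a_j$ whose coefficients are bounded functions of $m$, and so belongs to $\mathcal A$. $\square$
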